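\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cF}{\mathcal{F}}
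\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}

\title[Instability of elliptical eddies]{Spectral and nonlinear instability of elliptical eddies for the three-dimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider planar steady Euler flows under three-dimensional perturbations. Suppose that the cross-section is bounded and that the flow has a single stagnation point, near which the streamlines are non-circular ellipses to leading order. We prove that at every large vertical wave number $k$ the linearized operator has at least $ck$ unstable eigenvalues, with real parts asymptotically no smaller than the growth rate predicted by Pierrehumbert and Bayly. We deduce nonlinear instability: perturbations that are arbitrarily small in $C^\infty$ reach a fixed size in $L^2$ in logarithmic time. No symmetry, analyticity or smallness of the eccentricity is assumed. The method also yields Bayly's centrifugal instability for non-circular eddies, and the spectral instability of rectangular Taylor--Green vortices.
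\end{abstract}

\maketitle

\section{Introduction}
The motion of an ideal fluid in a vertically periodic cylinder $\Omega_\ell=\Omega\times(\Rr/\ell\Zz)$ is governed by the Euler equations
\begin{equation}\label{Euler}
\p_tu+u\cdot\na u+\na p=0,\quad \dv u=0\quad\text{in }\Omega_\ell,\qquad u\cdot n=0\quad\text{on }\p\Omega_\ell .
\end{equation}
The cross-section $\Omega$ is a smooth bounded planar domain or a rectangular torus, and points are written $(x,z)$ with $x\in\Omega$. Every planar steady flow is a steady solution $(U,0)$ of \eqref{Euler}. By a planar steady flow we mean
\begin{equation}\label{steady}
U=\na^\perp\psi=(-\p_2\psi,\p_1\psi),\qquad \omega=\Delta\psi,\qquad U\cdot\na\omega=0,
\end{equation}
where $\psi\in C^\infty(\overline\Omega)$ is locally constant on $\p\Omega$. Let $M=(\p_jU_i)_{i,j}$ be the Jacobian matrix of $U$. For perturbations $e^{ikz}(v,w)(x,t)$, with horizontal part $v$ and vertical part $w$, the linearization of \eqref{Euler} is
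\begin{equation}\label{lin}
(\p_t+U\cdot\na)v=-Mv-\na p,\qquad (\p_t+U\cdot\na)w=-ikp,\qquad \dv v+ikw=0,
\end{equation}
with $v\cdot n=0$ on $\p\Omega$. We denote by $L_k$ the generator of \eqref{lin} on the space of such perturbations with $v,w,\curl v\in L^2(\Omega)$.

Many planar flows are stable in two dimensions by Arnold's theorem \cite{Arnold}. In three dimensions, a vortex is expected to be unstable as soon as its streamlines are elliptical. This \emph{elliptical instability} was first found by expansions in a small eccentricity \cite{GDOP,MS,TW}. In 1986, Pierrehumbert \cite{Pie} argued from numerical computations that it is universal: an eddy with an elliptical core has growing modes of arbitrarily short vertical wavelength, at a rate that does not tend to zero with the wavelength. Bayly \cite{Bayly86} computed this rate from a Floquet problem for plane waves on an unbounded linear flow, which was analyzed further in \cite{Wal,BHL}. Formal constructions of eigenmodes from such Floquet problems are given in \cite{Bayly88,SJ98}. The survey \cite{Ker} describes the experiments and the role of this mechanism in the transition to turbulence.

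The general rigorous theory is based on geometric optics. Friedlander and Vishik \cite{FV} and Lifschitz and Hameiri \cite{LH} showed that such local growth rates bound the growth of the linearized semigroup from below, and Vishik \cite{Vis} showed that they determine its essential spectral radius. For an elliptical eddy, this gives exponential growth of the supremum over $k$ of the energy norm of $e^{tL_k}$. But the wave number has to increase with the length of the time interval. Since $L_k$ is not normal, this is compatible with merely transient growth at every fixed $k$. On the other hand, the known passages to nonlinear instability require an eigenvalue or a spectral gap \cite{FSV,Grenier,LZ}. For \emph{circular} vortices the eigenvalue problem reduces to an ODE. In that setting Gallay and Smets \cite{GS} proved spectral stability for a class of columnar vortices, while Albritton and O\.za\'nski \cite{AO} constructed unstable short-wave modes in the presence of an axial flow and deduced nonlinear instability.

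The question is therefore whether the local growth on non-circular streamlines is realized by eigenvalues, and whether it destabilizes the nonlinear equation. To our knowledge, this has remained open outside perturbative or explicitly solvable cases. We answer it for every single eddy with an elliptical core. A stagnation point $x_0\in\Omega$ is called a \emph{center} if $\na^2\psi(x_0)$ is definite, and an \emph{elliptical center} if in addition the two eigenvalues of $\na^2\psi(x_0)$ are distinct.

\begin{theo}[Bounded cross-section, informal version]\label{intro:1}
Let $\Omega$ be bounded, and suppose that the only stagnation point of $U$ in $\overline\Omega$ is an elliptical center. Let $\sigma_{\rm ell}>0$ be Bayly's growth rate for this center.

1) For every $r>0$ and all large $k$, $L_k$ has at least $c_rk$ eigenvalues with $\RE\ld>\sigma_{\rm ell}-r$ and $|\IM\ld|<r$, where $c_r>0$.

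2) For every period $\ell>0$, the flow $(U,0)$ is nonlinearly unstable in $L^2(\Omega_\ell)$ under perturbations that are small in $C^\infty$.
\end{theo}

\begin{theo}[Periodic cells, informal version]\label{intro:2}
Conclusion 1) also holds for the Taylor--Green vortices $\psi=\sin(x_1/a_1)\sin(x_2/a_2)$ on the torus, for all $0<a_1<a_2$.
\end{theo}

The precise statements are Theorems \ref{theo:spec} and \ref{theo:nonlin}, which cover centrifugal instability as well. The ellipticity assumption cannot simply be dropped: for rigid rotation in a disc, $M$ is antisymmetric and the energy of the perturbation is conserved. In contrast, the flow of constant vorticity is unstable for an open and dense set of uniformly convex cross-sections, although it is always stable in two dimensions (Example \ref{ex:convex}).

Our strategy comes from the work of Banihashemi, Mohammadkhani and Nguyen \cite{BMN} on the incompressible porous media equation. There the linearized operator has order zero, and its eigenvalues approach the largest local growth rate as the wave number in the direction of symmetry tends to infinity. An eigenvalue exceeding half of the growth bound then starts Grenier's iteration \cite{Grenier}. We follow this route with $z$ as the direction of symmetry, writing $L_k$ as a transport operator plus an operator bounded uniformly in $k$.

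The eigenvalues in \cite{BMN} are maxima of a Rayleigh quotient, which is not available here. We use instead a regularized determinant $\cD_k(\ld)$ whose zeros are the unstable eigenvalues of $L_k$. We prove that $\log|\cD_k|\le Ck$, and for large $\RE\ld$ we compute the limit of $k^{-1}\log\cD_k$ as an integral over the closed streamlines. If $\cD_k$ had only $o(k)$ zeros near the real axis, this limit could be continued analytically along that axis. However, its main part is the Laplace transform of a positive measure, and so it is singular at the local growth rate. Arguments of this kind are familiar for non-Hermitian Toeplitz matrices \cite{Hir}, and periodic orbits are used in a similar spirit to produce scattering resonances \cite{Sjo}.

For flows with saddle points our result is only spectral, and it requires the sign condition \eqref{sign} below, which holds for centrally symmetric cells. We do not treat general flows with saddles.

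\section{Local instability of closed streamlines}\label{sec:local}
Throughout the paper, $U$ is a flow \eqref{steady} whose stagnation points in $\overline\Omega$ are nondegenerate, that is, $\det M\ne0$ wherever $U=0$. There are then finitely many of them, and
\begin{equation}\label{invU}
\int_\Omega\frac{dx}{|U|}<\infty .
\end{equation}
Let $\Phi_t$ be the flow of $U$. Let $\kappa\ge\|M\|_{L^\infty}$ be a Lipschitz constant of $U$, and set $\tau_0=1/(10\kappa)$. Since $\frac{d}{dt}U(\Phi_tx)=(MU)(\Phi_tx)$, we have
\begin{equation}\label{slow}
|U(\Phi_tx)-U(x)|\le\tfrac18|U(x)|\quad\text{for }|t|\le\tau_0 .
\end{equation}
Let $\Gamma$ be the set of closed streamlines, that is, of nonconstant periodic orbits in $\Omega$. The period $\tau=\tau(\gamma)$ of $\gamma\in\Gamma$ is at least $\tau_0$ by \eqref{slow}. Outside finitely many level sets of $\psi$, which have measure zero, every point lies on a closed streamline. The value of $\psi$ is a local coordinate on $\Gamma$, and we write $d\gamma=|d\psi|$. If $t$ is the time along $\gamma$, the coarea formula gives $dx=dt\,d\gamma$.

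For $\gamma=\{x(t)\}\in\Gamma$ and $\eta\in\Rr$, set $\xi(t)=\eta\na\psi(x(t))$. This vector is $\tau$-periodic and satisfies $\dot\xi=-M^T\xi$. In geometric optics \cite{Bayly88,FV,LH}, the horizontal amplitude $a$ of a short wave with wave vector parallel to $(\xi,1)$ obeys
\begin{equation}\label{Bayly}
\dot a=-Ma+\frac{2\,\xi\cdot Ma}{1+|\xi|^2}\,\xi,\qquad M=M(x(t)).
\end{equation}
Using $\xi^\perp=\eta U$ and $(M-M^T)y=\omega y^\perp$, we find that solutions of \eqref{Bayly} satisfy
\begin{equation}\label{Bayly2}
\frac{d}{dt}(\xi\cdot a)=-\frac{2\,\xi\cdot Ma}{1+|\xi|^2},\qquad \frac{d}{dt}(\xi^\perp\cdot a)=-\omega\,\xi\cdot a .
\end{equation}
Let $\Pi(\gamma,\eta)$ be the monodromy matrix of \eqref{Bayly} over one period $\tau$. The coefficient matrix of \eqref{Bayly} is bounded by $\kappa$ and has trace $-\frac{d}{dt}\log(1+|\xi|^2)$. Hence $\Pi\in SL_2(\Rr)$.

\begin{defi}
The \emph{local growth rate} of $U$ is
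\[
\sigma_*=\sup\Big\{\frac{\log\mu}{\tau(\gamma)}:\ (\gamma,\eta)\in\Gamma\times\Rr,\ \ \mu>1\text{ is an eigenvalue of }\Pi(\gamma,\eta)\Big\}\le\kappa,
\]
with $\sigma_*=0$ if the set is empty. For a center $x_0$, \emph{Bayly's growth rate} $\sigma_{\rm ell}$ is the same quantity for the linear flow $x\mapsto M(x_0)x$ in the plane.
\end{defi}

We claim no novelty for the next proposition. The reduction to Hill's equation in (i) goes back to Waleffe \cite{Wal} (see also \cite{BHL}), and (ii) is the centrifugal criterion of \cite{Bayly88,SJ00}. We include a proof valid for all eccentricities.

\begin{prop}\label{prop:local}
(i) If $U$ has an elliptical center, then $\sigma_*\ge\sigma_{\rm ell}>0$.

(ii) Let $\varkappa$ be the signed curvature of a closed streamline $\gamma$, oriented by $U$. If $\omega\varkappa<0$ on $\gamma$, then $\sigma_*>0$.
\end{prop}

\begin{proof}
{\bf 1.} Place the center at the origin. Let $\gamma_r=\{x(t)\}$ be the streamline through $re_1$, and take $\eta=\eta_0/r$. As $r\to0$, $x(t)/r$ converges to $e^{tM(0)}e_1$, locally uniformly in $t$. The period, the matrix $M(x(t))$ and the vector $\xi(t)$ converge to those of the linear flow with parameter $\eta_0$. Hence the monodromy matrices converge, and $\sigma_*\ge\sigma_{\rm ell}$.

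{\bf 2.} Consider the linear flow. After a rotation, and a rescaling and possibly a reversal of time, $\psi=\frac12(h_1x_1^2+h_2x_2^2)$ with $h_1>h_2>0$ and $h_1h_2=1$. Then $M^2=-1$, $\tau=2\pi$, and $\xi$ is a multiple of $(\sqrt{h_1}\cos t,\sqrt{h_2}\sin t)$. Thus
\[
\rho:=1+|\xi|^2=1+b(1+\delta\cos2t),\qquad \delta=\frac{h_1-h_2}{h_1+h_2}\in(0,1),
\]
where $b>0$ can be prescribed by choosing $\eta$. The quantities $d=\xi\cdot a$ and $e=\xi\cdot Ma=-\dot\xi\cdot a$ determine $a$. They satisfy $\dot d=-2e/\rho$ and $\dot e=2d-\dot\rho e/\rho$, so that $\frac{d}{dt}(\rho^2\dot d)=-4\rho d$. Since $\ddot\rho=-4(\rho-1-b)$, the function $c=\rho d$ solves
\begin{equation}\label{Hill}
\ddot c+Q_bc=0,\qquad Q_b(t)=4-\frac{4b}{1+b(1+\delta\cos2t)} .
\end{equation}
The coefficient $Q_b$ is even and $\pi$-periodic, and $\Pi$ is conjugate to the square of the monodromy matrix of \eqref{Hill} over $[0,\pi]$. Let $c_1,c_2$ be the solutions with data $(c,\dot c)(0)=(1,0)$ and $(0,1)$. By evenness, the trace of the latter matrix is $4c_1(\frac\pi2)\dot c_2(\frac\pi2)-2$; see \cite[Chapter 1]{MW}. To obtain $\tr\Pi>2$, it therefore suffices to find $b>0$ such that $c_1(\frac\pi2)\dot c_2(\frac\pi2)<0$.

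{\bf 3.} Let $E_1(b)$ and $E_2(b)$ be the minima of $\int_0^{\pi/2}(\dot f^2-Q_bf^2)$ over $L^2$-normalized $f\in H^1(0,\frac\pi2)$ with $f(\frac\pi2)=0$ and with $f(0)=0$, respectively. Both are continuous in $b\ge0$ and equal $-3$ at $b=0$. As $b\to\infty$, $Q_b$ converges uniformly to $4-4/(1+\delta\cos2t)$. The limiting equation has the positive solution $1+\delta\cos2t$, which satisfies Neumann conditions at both ends. The limiting quadratic form is therefore nonnegative and vanishes only on multiples of this function. It follows that $E_1,E_2>0$ for large $b$, and so $E_1+E_2=0$ for some $b>0$.

Fix this $b$, and let $f\ge0$ be the minimizer for $E_2$. Its nonincreasing rearrangement $f^*$ vanishes at $\frac\pi2$, differs from $f$, and has no larger Dirichlet integral. Since $Q_b$ is strictly decreasing on $[0,\frac\pi2]$, we have $\int Q_b(f^*)^2>\int Q_bf^2$. Hence $E_1<0<E_2$. By Sturm's theory, $E_2>0$ gives $c_2>0$ on $(0,\frac\pi2]$ and $\dot c_2(\frac\pi2)>0$, while $E_1<0$ gives a zero of $c_1$ in $(0,\frac\pi2)$. The zeros of $c_1$ and $c_2$ interlace, so $c_1$ has no other zero in $(0,\frac\pi2]$. Thus $c_1(\frac\pi2)<0$, which proves (i).

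{\bf 4.} For (ii), take $\eta\ne0$. The vector $\xi$ turns at the rate $\varkappa|U|$, and $\omega$ is constant on $\gamma$. By \eqref{Bayly2} and $\xi\cdot Ma=-\dot\xi\cdot a$, the variables $y_1=\xi^\perp\cdot a$ and $y_2=-\omega(1+|\xi|^{-2})\,\xi\cdot a$ satisfy
\[
\dot y_1=\frac{|\xi|^2}{1+|\xi|^2}\,y_2,\qquad \dot y_2=-\frac{2\omega\varkappa|U|}{|\xi|^2}\,y_1 .
\]
Both coefficients are positive, so both diagonal entries of the monodromy matrix exceed $1$. Hence $\tr\Pi>2$.
\end{proof}

\section{Instability in the cylinder and the torus}
Let $\mathcal U$ be the class of flows \eqref{steady} with nondegenerate stagnation points such that $\sigma_*>0$ and, for some $\tau_*<\infty$,
\begin{equation}\label{sign}
\tr\Pi(\gamma,\eta)\ge-2\quad\text{for all }\eta\in\Rr\text{ and all }\gamma\in\Gamma\text{ with }\tau(\gamma)>\tau_* .
\end{equation}
We call $U$ \emph{saddle-free} if $\Omega$ is a bounded planar domain, $U\ne0$ on $\p\Omega$, and every stagnation point is a center. The periods of a saddle-free flow are bounded (Lemma \ref{lemm:flow}), so \eqref{sign} holds automatically for such flows.

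\begin{theo}[Spectral instability]\label{theo:spec}
Let $U\in\mathcal U$ and $0<r<\sigma_*/2$. There exist $c,C,k_*>0$ such that for every real $k\ge k_*$, the number of eigenvalues of $L_k$ in
\[
\cO_r=\{\ld\in\Cc:\ \RE\ld>\sigma_*-r,\ |\IM\ld|<r\},
\]
counted with algebraic multiplicity, lies between $ck$ and $Ck$.
\end{theo}

\begin{theo}[Nonlinear instability]\label{theo:nonlin}
Let $U$ be saddle-free with $\sigma_*>0$, and let $\ell>0$. There exist constants $\alpha,\theta,\nu>0$ and a divergence-free field $\phi\in C^\infty(\overline{\Omega_\ell};\Rr^3)$, tangent to the boundary, with the following property. For every $\delta\in(0,\theta)$, the solution $u$ of \eqref{Euler} with initial data $(U,0)+\delta\phi$ is smooth up to the time $T_\delta=\frac1\alpha\log\frac\theta\delta$, and
\[
\|u(T_\delta)-(U,0)\|_{L^2(\Omega_\ell)}\ge\nu .
\]
If $L_0$ has no eigenvalue with positive real part, then $u(T_\delta)$ is at $L^2$ distance at least $\nu$ from every field independent of $z$.
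\end{theo}

Together with Proposition \ref{prop:local} (i), these results imply Theorem \ref{intro:1}. The first example below gives Theorem \ref{intro:2}.

\begin{exam}
Let $\psi=\sin(x_1/a_1)\sin(x_2/a_2)$ with $0<a_1<a_2$. The stagnation points are nondegenerate and the centers are elliptical. Each closed streamline is invariant under the point reflection in the center of its cell, which preserves $\psi$. Hence $M(t+\frac\tau2)=M(t)$ and $\xi(t+\frac\tau2)=-\xi(t)$, so that \eqref{Bayly} has period $\frac\tau2$. Thus $\Pi$ is the square of a matrix in $SL_2(\Rr)$, and $\tr\Pi\ge-2$. Consequently $U\in\mathcal U$.
\end{exam}

\begin{exam}\label{ex:convex}
Let $\Omega$ be convex with boundary of positive curvature, and let $\Delta\psi=1$ in $\Omega$, $\psi=0$ on $\p\Omega$. This flow is stable in two dimensions, because the vorticity of a planar perturbation is transported. By \cite{CC} and Hopf's lemma, it has exactly one stagnation point, say $0$, and this point is a center. Theorem \ref{intro:1} applies unless $\na^2\psi(0)=\frac12 I$. The condition $\na^2\psi(0)\ne\frac12I$ is open under smooth perturbations of $\Omega$. It is also dense. Indeed, if it fails, set $\psi_s=\psi+s(x_1^2-x_2^2+C)$ with $C>(\operatorname{diam}\Omega)^2$. As $s\downarrow0$, the domains $\{\psi_s<0\}$ converge smoothly to $\Omega$, and $\psi_s$ is the corresponding stream function, with an elliptical center at $0$.
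\end{exam}

In the rest of this section we fix $U\in\mathcal U$. We set $\beta=\sigma_*/4$ and choose $\eps\in(0,1]$ with $\eps\|\omega\|_{L^\infty}\le\beta$. Constants may depend on $U$ and $\eps$. Unlabeled norms are $L^2$ norms or the associated operator norms.

\subsection{The linearized operator}
We first embed $L_k$ in an operator that acts on unconstrained functions. For $v\in L^2(\Omega;\Cc^2)$, let $p=p_k[v]\in H^1(\Omega)$ solve
\begin{equation}\label{pressure}
\int_\Omega\na p\cdot\na\varphi+k^2p\varphi=-2\int_\Omega Mv\cdot\na\varphi\qquad\forall\varphi\in H^1(\Omega).
\end{equation}
Then $\|\na p\|^2+k^2\|p\|^2\le4\kappa^2\|v\|^2$. For fixed $k$, the map $v\mapsto(\na p,kp)$ is bounded on every $H^m$, by regularity for the Neumann problem.

Let $\cH=L^2(\Omega;\Cc^4)$, with elements $F=(v,w,\zeta)$, and write $JF=v$. For $k\neq0$ define
\begin{gather*}
X_k=\Big\{F\in\cH:\ v\in H^1,\ v\cdot n|_{\p\Omega}=0,\ \dv v+ikw=0,\ \zeta=\frac\eps k\curl v\Big\},\\
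B_kv=\Big(-Mv-\na p_k[v],\ -ikp_k[v],\ -\frac\eps k\,v\cdot\na\omega\Big),\qquad NF=(0,\,0,\,i\eps\omega w).
\end{gather*}
For $k=0$ we replace $\eps/k$ by $1$ and $N$ by $0$. We will use the classical regularity estimate for fields tangent to the boundary,
\begin{equation}\label{divcurl}
\|v\|_{H^{m+1}}\le C_m\big(\|\dv v\|_{H^m}+\|\curl v\|_{H^m}+\|v\|\big).
\end{equation}
It shows that $X_k$ is closed and that $J$ is compact on $X_k$. We identify $X_k$ with the space on which $L_k$ acts. Let $P_k$ be the orthogonal projection of $\cH$ onto $X_k$, and set
\[
\widetilde L_k=-A+N+K_k,\qquad A=U\cdot\na,\qquad K_k=B_kJP_k .
\]
Here $-A$ generates the unitary group $F\mapsto F\circ\Phi_{-t}$, and $K_k$ is compact. Moreover $\|N\|\le\beta$, $N^2=0$, and $N$ commutes with $e^{-tA}$ by \eqref{steady}. In particular $e^{t(N-A)}=(1+tN)e^{-tA}$.

\begin{lemm}\label{lemm:ext}
The group $e^{t\widetilde L_k}$ preserves $X_k$, and its restriction to $X_k$ is the solution operator of \eqref{lin}. In the half-plane $\RE\ld>\beta$, the operators $\widetilde L_k$ and $L_k$ have the same eigenvalues and generalized eigenfunctions.
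\end{lemm}

\begin{proof}
{\bf 1.} With $p=p_k[v]$, the two evolution equations in \eqref{lin} are a bounded perturbation of a transport equation in every $H^m$. Smooth data in $X_k$ thus give a smooth solution. If $\varphi$ is smooth on $\overline\Omega$ and $(\p_t+A)\varphi=0$, then $(\p_t+A)\na\varphi=-M^T\na\varphi$, and \eqref{pressure} yields
\[
\frac{d}{dt}\int_\Omega v\cdot\na\varphi-ikw\varphi=-\int_\Omega(2Mv+\na p)\cdot\na\varphi+k^2p\varphi=0 .
\]
So the divergence constraint and the boundary condition persist. Taking the curl in \eqref{lin} gives $(\p_t+A)\curl v=ik\omega w-v\cdot\na\omega$. Hence the associated $F(t)\in X_k$ solves $\p_tF=\widetilde L_kF$. Smooth elements are dense in $X_k$, and the first claim follows.

{\bf 2.} Let $F(t)=e^{t\widetilde L_k}F_0$ with $F_0\in\cH$. Fix $t$ and set $F'=(1-P_k)F(t)$. By Step 1, $\dist(F(t+h),X_k)\le\|e^{h\widetilde L_k}F'\|$. Since $K_kF'=0$, Duhamel's formula gives
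\[
e^{h\widetilde L_k}F'=e^{-hA}F'+hNF'+o(h)\quad\text{as }h\downarrow0 .
\]
The upper right derivative of the continuous function $\dist(F(t),X_k)$ is thus at most $\beta\dist(F(t),X_k)$. Therefore
\begin{equation}\label{quotient}
\dist(F(t),X_k)\le e^{\beta t}\dist(F_0,X_k),\qquad t\ge0 .
\end{equation}
If $F_0$ is a generalized eigenfunction, then $F(t)$ is $e^{\ld t}$ times a polynomial in $t$. When $\RE\ld>\beta$, \eqref{quotient} forces this polynomial to vanish modulo $X_k$. Thus $F_0\in X_k$.
\end{proof}

By Lemma \ref{lemm:proj} in the appendix, $K_k$ gains one derivative at the scale $1/k$:
\begin{equation}\label{smoothing}
\|K_kF\|\le C\big\|(1-k^{-2}\Delta)^{-1/2}F\big\|_{L^2(\Rr^2)}\le C\|F\|,\qquad k\ge1 .
\end{equation}
Here $C$ is independent of $k$, and $F$ is extended by zero. Whenever $1-k^{-2}\Delta$ is inverted on $\Rr^2$, a torus is identified with a fundamental rectangle.

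We now find the limit of $K_k$ on short waves. For $\xi\in\Rr^2$ and $a\in\Cc^2$, set
\[
\iota(\xi)a=(a,\,-\xi\cdot a,\,i\eps\,\xi^\perp\cdot a),\qquad
B(x,\xi)a=\Big(-Ma+\frac{2\,\xi\cdot Ma}{1+|\xi|^2}\xi,\ \frac{2\,\xi\cdot Ma}{1+|\xi|^2},\ 0\Big).
\]
Let $P(\xi)$ be the orthogonal projection of $\Cc^4$ onto the range $X(\xi)$ of $\iota(\xi)$, and let $K(x,\xi)=B(x,\xi)JP(\xi)$. Since $|\iota(\xi)a|^2\ge(1+\eps^2|\xi|^2)|a|^2$, we have
\begin{equation}\label{Kdecay}
|K(x,\xi)|\le C_0(1+|\xi|^2)^{-1/2}.
\end{equation}

\begin{lemm}\label{lemm:symbol}
Let $\eta\in\Rr$ and $\xi=\eta\na\psi(x)$.

(i) For every $f\in\cH$, as $k\to\infty$,
\[
e^{-ik\eta\psi}K_k(e^{ik\eta\psi}f)\to K(x,\xi)f\ \text{ in }\cH,\qquad
\big\|(1-k^{-2}\Delta)^{-1/2}(e^{ik\eta\psi}f)\big\|\to\big\|(1+|\xi|^2)^{-1/2}f\big\| .
\]

(ii) Along $\gamma\in\Gamma$, write $K(t)=K(x(t),\xi(t))$, and let $\dot Y=(N+K(t))Y$ with $Y(0)=I$. Two of the eigenvalues of $Y(\tau)$ are those of $\Pi(\gamma,\eta)$. The other two have modulus at most $e^{\beta\tau}$.
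\end{lemm}

\begin{proof}
(i) All operators involved are bounded uniformly in $k\ge1$. It therefore suffices to treat $P_k$, $B_k$ and $(1-k^{-2}\Delta)^{-1}$ separately, on amplitudes in $C_c^\infty(\Omega)$. Write $E=e^{ik\eta\psi}$ and $\iota_kv=(v,\frac ik\dv v,\frac\eps k\curl v)$.

Decompose $f=\iota(\xi)a+f'$, where $\iota(\xi)^*f'=0$ pointwise. The element $\iota_k(Ea)$ of $X_k$ equals $E\iota(\xi)a+O(k^{-1})$. For every $\iota_kv\in X_k$, an integration by parts gives $|\langle\iota_kv,Ef'\rangle|\le Ck^{-1}\|v\|$. Hence $P_k(Ef)=EP(\xi)f+O(k^{-1})$.

Next let $v=Ea$ and $\tilde p=\frac{2i}{k}E\,\frac{\xi\cdot Ma}{1+|\xi|^2}$. Then $(k^2-\Delta)\tilde p-2\dv(Mv)=O(1)$ in $L^2$, and both $v$ and $\tilde p$ have compact support. The energy estimate for \eqref{pressure} gives
\[
\|\na(p_k[v]-\tilde p)\|+k\|p_k[v]-\tilde p\|=O(k^{-1}).
\]
Thus $B_k(Ea)=EB(x,\xi)a+O(k^{-1})$, which proves the first limit. Finally, $(1-k^{-2}\Delta)\big(E(1+|\xi|^2)^{-1}f\big)=Ef+O(k^{-1})$. We apply $(1-k^{-2}\Delta)^{-1}$ and pair with $Ef$ to obtain the second limit.

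(ii) By \eqref{Bayly2}, if $a$ solves \eqref{Bayly}, then $F=\iota(\xi)a$ solves $\dot F=(N+K)F$. So $Y(t)$ maps $X(\xi(0))$ onto $X(\xi(t))$, and the restriction of $Y(\tau)$ to $X(\xi(0))$ is conjugate to $\Pi$. Since $K(t)$ vanishes on $X(\xi(t))^\perp$, the proof of \eqref{quotient} shows that $e^{-\beta t}\dist(F(t),X(\xi(t)))$ is nonincreasing for every solution $F$. The map induced by $Y(\tau)$ on $\Cc^4/X(\xi(0))$ thus has norm at most $e^{\beta\tau}$.
\end{proof}

\subsection{Trace asymptotics}
For $\RE\ld>0$ and $k\ge1$, let $R=(\ld+A)^{-1}=\int_0^\infty e^{-\ld t}e^{-tA}dt$, and define
\[
T_k(\ld)=(1+NR)K_kR,\qquad S_k(\ld)=(1-k^{-2}\Delta)^{-1/2}R .
\]
By \eqref{smoothing},
\begin{equation}\label{TS}
\|T_k(\ld)F\|\le C\|S_k(\ld)F\|\le\frac{C}{\RE\ld}\|F\|,\qquad\RE\ld\ge\beta .
\end{equation}
The next lemma shows that the squared Hilbert--Schmidt norm of $S_k$ is of order $k$. This is the same order as the contribution of the closed streamlines to the traces.

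\begin{lemm}\label{lemm:HS}
We have $\|S_k(\ld)\|_\HS^2\le Ck$ for $\RE\ld\ge\beta$ and $k\ge1$. For real $\ld\ge\beta$,
\begin{equation}\label{HSlimit}
\lim_{k\to\infty}\frac1k\|S_k(\ld)\|_\HS^2=\frac1\ld\int_\Omega\frac{\coth(\ld\tau/2)}{|U|}\,dx,
\end{equation}
where $\tau$ is the period of the streamline through $x$.
\end{lemm}

\begin{proof}
{\bf 1.} Let $G(|x|)$ be the kernel of $(1-\Delta)^{-1}$ on $\Rr^2$. The function $G$ is positive and decreasing, with $G(s)\le C/s$ and $\int_\Rr G(|s|)ds=\frac12$. The kernel $H_k$ of $(1-k^{-2}\Delta)^{-1/2}$ is positive and even, and $H_k*H_k=k^2G(k|\cdot|)$. On each of the four components, $S_k$ has the kernel $\int_0^\infty e^{-\ld t}H_k(y-\Phi_tx)\,dt$. Its modulus does not decrease when $\ld$ is replaced by $\RE\ld$, so we may assume that $\ld$ is real. By Tonelli's theorem and the invariance of $dx$ under $\Phi_t$,
\begin{equation}\label{HSformula}
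\frac1k\|S_k(\ld)\|_\HS^2=\frac2\ld\int_\Omega I_k(x)\,dx,\qquad I_k(x)=\int_\Rr e^{-\ld|t|}\,kG\big(k|\Phi_tx-x|\big)\,dt .
\end{equation}

{\bf 2.} We claim that for every time interval $\mathcal I$ of length $\tau_0$,
\begin{equation}\label{dominate}
\int_{\mathcal I}kG\big(k|\Phi_tx-x|\big)\,dt\le\frac{C}{|U(x)|}.
\end{equation}
If $|\Phi_tx-x|\ge|U(x)|/(4\kappa)$ throughout $\mathcal I$, this follows from $G(s)\le C/s$. Otherwise $|U(\Phi_{t'}x)-U(x)|\le\frac14|U(x)|$ for some $t'\in\mathcal I$. By \eqref{slow}, $|U(\Phi_tx)-U(x)|\le\frac12|U(x)|$ on all of $\mathcal I$. The component of $\Phi_tx-x$ in the direction of $U(x)$ then increases with speed at least $\frac12|U(x)|$. Using this component as the variable of integration, we obtain \eqref{dominate}.

On the torus, distances in the fundamental rectangle are at least the distances on the torus. We lift the arc $\{\Phi_tx:t\in\mathcal I\}$ to the plane, and apply the same argument to each of the boundedly many lifts of $x$ that are nearest to some point of the arc.

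{\bf 3.} Summing \eqref{dominate} gives $I_k\le C/|U|$, so the uniform bound follows from \eqref{invU}. If $x$ lies on a closed streamline, then $|\Phi_tx-x|\ge c_x\dist(t,\tau\Zz)$. Substituting $t=m\tau+s/k$ near each return time, we find for almost every $x$ that
\[
I_k(x)\to\sum_{m\in\Zz}e^{-\ld|m|\tau}\int_\Rr G(|U(x)||s|)\,ds=\frac{\coth(\ld\tau/2)}{2|U(x)|}.
\]
Dominated convergence in \eqref{HSformula} yields \eqref{HSlimit}.
\end{proof}

The matrix $N$ is constant along each streamline. We expand the matrix $Y$ of Lemma \ref{lemm:symbol} as $Y=\sum_{n\ge0}Y_n$, where $Y_0(t)=e^{tN}$ and
\[
Y_n(t)=\int_{0<t_1<\dots<t_n<t}e^{(t-t_n)N}K(t_n)e^{(t_n-t_{n-1})N}\cdots K(t_1)e^{t_1N}\,dt_1\cdots dt_n .
\]
We also introduce the weight
\begin{equation}\label{weight}
W(\gamma,\eta)=\int_0^\tau\frac{dt}{1+|\xi(t)|^2},\qquad \int_{\Gamma\times\Rr}W\,d\gamma\,d\eta=\pi\int_\Omega\frac{dx}{|U|}<\infty .
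\end{equation}

\begin{prop}\label{prop:trace}
For every real $\ld\ge\beta$ and every $n\ge2$,
\[
\lim_{k\to\infty}\frac{2\pi}{k}\,\frac{\Tr T_k(\ld)^n}{n}=\int_{\Gamma\times\Rr}\sum_{m\ge1}\frac{e^{-m\ld\tau}}{m}\tr Y_n(m\tau)\,d\gamma\,d\eta .
\]
\end{prop}

\begin{proof}
{\bf 1.} Up to a null set, $\Omega$ is a countable disjoint union of bands, each swept out by the closed streamlines in a compact arc of $\Gamma$. On a band $\mathcal B$, we measure the time $t$ along the streamlines from a fixed transversal. Let $(f_q)$ be the countable family of all functions
\[
\tau^{-1/2}\,1_{\mathcal B}\,e^{2\pi ijt/\tau}\,\mathbf e,
\]
where $\mathcal B$ is one of the bands, $j\in\Zz$, and $\mathbf e$ is a vector of the standard basis of $\Cc^4$. On each streamline $\gamma\subset\mathcal B$, the functions associated with $\mathcal B$ form an orthonormal basis of $L^2(\gamma,dt;\Cc^4)$. Set $e_{q,\eta}=e^{ik\eta\psi}f_q$, and let $\mathfrak m$ be the product of counting measure in $q$ and Lebesgue measure in $\eta$. Parseval's identity in $t$ and Plancherel's identity in $\psi$ give $\int|\langle F,e_{q,\eta}\rangle|^2d\mathfrak m=\frac{2\pi}k\|F\|^2$. Consequently, for Hilbert--Schmidt operators $Z$ and $Z'$,
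\begin{equation}\label{frame}
\frac{2\pi}k\|Z\|_\HS^2=\int\|Ze_{q,\eta}\|^2d\mathfrak m,\qquad
\frac{2\pi}k\Tr(ZZ')=\int\langle ZZ'e_{q,\eta},e_{q,\eta}\rangle\,d\mathfrak m .
\end{equation}

{\bf 2.} The operator $R$ commutes with multiplication by $e^{ik\eta\psi}$. By Lemma \ref{lemm:symbol} (i), we have the pointwise limit
\[
g_k(q,\eta):=\|S_ke_{q,\eta}\|\ \to\ g(q,\eta):=\big\|(1+\eta^2|U|^2)^{-1/2}Rf_q\big\| .
\]
Since $Rf_q=(\ld+2\pi ij/\tau)^{-1}f_q$,
\[
\int g^2d\mathfrak m=4\int_\Omega\frac{\pi}{|U|}\,\frac1\tau\sum_{j\in\Zz}\frac{1}{\ld^2+(2\pi j/\tau)^2}\,dx
=\frac{2\pi}\ld\int_\Omega\frac{\coth(\ld\tau/2)}{|U|}\,dx .
\]
By \eqref{HSlimit} and \eqref{frame}, this number is the limit of $\int g_k^2\,d\mathfrak m$. Pointwise convergence together with convergence of the norms implies that $g_k\to g$ in $L^2(\mathfrak m)$.

{\bf 3.} Let $T^\eta=(1+NR)K(x,\eta\na\psi)R$. By Lemma \ref{lemm:symbol} (i), $e^{-ik\eta\psi}T_ke^{ik\eta\psi}\to T^\eta$ strongly. These operators are uniformly bounded, so
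\[
\langle T_k^ne_{q,\eta},e_{q,\eta}\rangle\to\langle(T^\eta)^nf_q,f_q\rangle\quad\text{for all }(q,\eta).
\]
The convergence is bounded on any set $\mathcal E$ consisting of finitely many $q$ and a bounded interval of $\eta$. On the complement, \eqref{TS}, \eqref{frame} and Lemma \ref{lemm:HS} give
\[
\int_{\mathcal E^c}|\langle T_k^{n-1}e_{q,\eta},T_k^*e_{q,\eta}\rangle|\,d\mathfrak m
\le C_n\|g_k\|_{L^2(\mathcal E^c)}\,k^{-1/2}\|T_k^*\|_\HS\le C_n'\|g_k\|_{L^2(\mathcal E^c)} .
\]
By Step 2, the right side tends to $C_n'\|g\|_{L^2(\mathcal E^c)}$, which is small when $\mathcal E$ is large. Hence
\begin{equation}\label{tracelimit}
\frac{2\pi}k\Tr T_k^n\to\int\langle(T^\eta)^nf_q,f_q\rangle\,d\mathfrak m=\int_{\Gamma\times\Rr}\Tr(T^{\gamma,\eta})^n\,d\gamma\,d\eta .
\end{equation}
Here we used that $T^\eta$ acts on each streamline separately, as an operator $T^{\gamma,\eta}$ on $L^2(\Rr/\tau\Zz;\Cc^4)$ in which $R=(\ld+\p_t)^{-1}$. By \eqref{Kdecay}, $\|T^{\gamma,\eta}\|\le C$ and $\|T^{\gamma,\eta}\|_\HS^2\le CW$. So \eqref{weight} justifies the use of Fubini's theorem in \eqref{tracelimit}.

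{\bf 4.} By cyclicity, $\Tr(T^{\gamma,\eta})^n=\Tr(KR_N)^n$, where
\[
R_Nf(t)=R(1+NR)f(t)=\int_0^\infty e^{s(N-\ld)}f(t-s)\,ds .
\]
The trace of a product of $n\ge2$ Hilbert--Schmidt operators is the integral of the cyclic product of their kernels. In this product the $n$ positive delays $s$ add up to $m\tau$ for some integer $m\ge1$. Thus
\[
\Tr(KR_N)^n=\sum_{m\ge1}e^{-m\ld\tau}\int_0^\tau dt_n\int_{t_n-m\tau<t_1<\dots<t_{n-1}<t_n}\Xi_m\,dt_1\cdots dt_{n-1},
\]
where
\[
\Xi_m=\tr\big[K(t_n)e^{(t_n-t_{n-1})N}K(t_{n-1})\cdots K(t_1)e^{(t_1-t_n+m\tau)N}\big].
\]
The quantity $\Xi_m$ depends only on the unordered set $\{t_1,\dots,t_n\}\subset\Rr/m\tau\Zz$, and is unchanged when all the points are shifted by $\tau$. Let $Z_m$ be its integral over $(\Rr/m\tau\Zz)^n$. The $m$-th integral above equals $Z_m/(m\,(n-1)!)$, whereas $\tr Y_n(m\tau)=Z_m/n!$. Inserting this into \eqref{tracelimit} completes the proof.
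\end{proof}

\subsection{Spectral instability}
We use the following three classical results.

\smallskip
(a) \emph{Regularized determinants} \cite[Chapter IV]{GK}, \cite[Section 4]{GLMZ}. For a Hilbert--Schmidt operator $T$, one has $\log|\det_2(1-T)|\le\frac12\|T\|_\HS^2$, and $\det_2(1-TZ)=\det_2(1-ZT)$ for bounded $Z$. If $\|T\|<1$, then $\det_2(1-T)=\exp(-\sum_{n\ge2}\frac1n\Tr T^n)$. Let $L^0$ be closed and $K$ bounded, and suppose that $K(\ld-L^0)^{-1}$ is Hilbert--Schmidt on a connected open subset of the resolvent set of $L^0$. Then $\det_2(1-K(\ld-L^0)^{-1})$ is holomorphic there. Unless it vanishes identically, its zeros are the eigenvalues of $L^0+K$, and their orders are the algebraic multiplicities.

(b) \emph{Landau's theorem} \cite[Chapter II, \S5]{Wid}. If the Laplace transform of a positive measure on $[0,\infty)$ has a finite abscissa of convergence $\sigma$, then it has no holomorphic extension to a neighborhood of the point $\sigma$.

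(c) \emph{Compactness of subharmonic functions} \cite[Theorem 4.1.9]{Hor}. On a connected open set, a sequence of subharmonic functions that is uniformly bounded above either tends to $-\infty$ locally uniformly, or has a subsequence converging in $L^1_{\rm loc}$.

\begin{proof}[Proof of Theorem \ref{theo:spec}]
{\bf 1.} Let $\cD_k(\ld)=\det_2(1-T_k(\ld))$ for $\RE\ld>\beta$. By \eqref{TS}, there is $\Lambda_0>\beta+C_0$ such that $\|T_k(\ld)\|\le\frac12$ for $\RE\ld\ge\Lambda_0$ and all $k\ge1$. In particular $\cD_k$ has no zeros there. We have $(\ld+A-N)^{-1}=R(1+NR)$. Hence, by (a) and Lemma \ref{lemm:ext}, the zeros of $\cD_k$ are the eigenvalues of $L_k$ in $\RE\ld>\beta$, with multiplicity. Moreover, \eqref{TS} and Lemma \ref{lemm:HS} give
\begin{equation}\label{upper}
\log|\cD_k(\ld)|\le Ck,\qquad\RE\ld>\beta .
\end{equation}

{\bf 2.} We compute the limit of $k^{-1}\log\cD_k$ in $\RE\ld>\Lambda_0$. Set $y_m=\int_0^{m\tau}|K(t)|dt$. By \eqref{Kdecay} and the Cauchy--Schwarz inequality,
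\begin{equation}\label{Dyson}
|Y_n(m\tau)|\le e^{\beta m\tau}\frac{y_m^n}{n!},\qquad y_m\le C_0m\tau,\qquad y_m^2\le C_0^2m^2\tau W .
\end{equation}
Since $\tau\ge\tau_0$, the last inequality implies that for every $s>0$,
\begin{equation}\label{sum}
\sum_{m\ge1}\frac{y_m^2}{m}e^{-sm\tau}\le C_sW .
\end{equation}
Define $c_m=\sum_{n\ge2}\tr Y_n(m\tau)$. By \eqref{Dyson},
\begin{equation}\label{cm}
|c_m|\le\sum_{n\ge2}|\tr Y_n(m\tau)|\le2y_m^2e^{y_m+\beta m\tau}.
\end{equation}
In view of \eqref{weight} and \eqref{sum}, the formula
\[
\cF(\ld)=\int_{\Gamma\times\Rr}\sum_{m\ge1}\frac{e^{-m\ld\tau}}m\,c_m\,d\gamma\,d\eta
\]
defines a holomorphic function in $\RE\ld>\Lambda_0$, and the sum over $n$ may be taken outside the integral. In the same half-plane $|\Tr T_k^n|\le2^{2-n}Ck$. We may therefore sum Proposition \ref{prop:trace} over $n$ when $\ld$ is real. By Vitali's theorem,
\begin{equation}\label{limit}
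-\frac{2\pi}k\log\cD_k=\frac{2\pi}k\sum_{n\ge2}\frac{\Tr T_k^n}n\ \to\ \cF\quad\text{locally uniformly in }\RE\ld>\Lambda_0 .
\end{equation}

{\bf 3.} We isolate the growing multipliers. Let $H\subset\Gamma\times\Rr$ be the open set on which $\Pi$ has an eigenvalue $\mu$ with $|\mu|>e^{2\beta\tau}$. Since $\Pi\in SL_2(\Rr)$, this eigenvalue is real and unique. Let $H_\pm$ be the part of $H$ where $\pm\mu>0$. On $H$, Lemma \ref{lemm:symbol} (ii) and \eqref{Dyson} give $e^{2\beta m\tau}<|Y(m\tau)|\le e^{\beta m\tau+y_m}$, so that
\begin{equation}\label{ylarge}
y_m>\beta m\tau\quad\text{on }H .
\end{equation}
Taking $m=1$, we find $W\ge\beta^2\tau_0/C_0^2$ on $H$. Thus $H$ has finite measure by \eqref{weight}.

We claim that on all of $\Gamma\times\Rr$,
\begin{equation}\label{remainder}
|c_m-1_H\,\mu^m|\le Cy_m^2e^{2\beta m\tau}.
\end{equation}
If $y_m\le\beta\tau_0$, then $(\gamma,\eta)\notin H$ by \eqref{ylarge}, and \eqref{remainder} follows from \eqref{cm}. If $y_m>\beta\tau_0$, we write
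\[
c_m=\tr Y(\tau)^m-\tr Y_0(m\tau)-\tr Y_1(m\tau).
\]
Lemma \ref{lemm:symbol} (ii) and \eqref{Dyson} then bound the left side of \eqref{remainder} by $(8+4y_m)e^{2\beta m\tau}$. This proves the claim.

By \eqref{remainder}, \eqref{sum} and \eqref{weight}, we have $\cF=\cF_0+\cF_-+\cF_+$, where $\cF_0$ is holomorphic in $\RE\ld>2\beta=\sigma_*/2$ and
\[
\cF_-(\ld)=-\int_{H_-}\log\big(1+|\mu|e^{-\ld\tau}\big)\,d\gamma\,d\eta,\qquad
\cF_+(\ld)=\int_{H_+}\sum_{m\ge1}\frac{\mu^m}me^{-m\ld\tau}\,d\gamma\,d\eta .
\]

{\bf 4.} It suffices to prove the lower bound when $r<\pi/(2\tau_*)$. We claim that $\cF$ then has no holomorphic continuation to $\cO_r$.

On $H_-$ we have $\tr\Pi<-2$, so $\tau\le\tau_*$ by \eqref{sign}, and $|\mu|\le e^{\kappa\tau_*}$. For $\ld\in\cO_r$, the number $|\mu|e^{-\ld\tau}$ is thus bounded and has positive real part. Hence $\cF_-$ is holomorphic in $\cO_r$, and so is $\cF_0$.

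The function $\cF_+$ is the Laplace transform of a positive measure. It converges for real $\ld>\sigma_*$, because $H_+$ has finite measure and $\mu e^{-\ld\tau}\le e^{-(\ld-\sigma_*)\tau_0}$ on $H_+$. It diverges for real $\ld<\sigma_*$, because then $\mu e^{-\ld\tau}>1$ on a nonempty open subset of $H_+$. By (b), $\cF_+$ is singular at the point $\sigma_*\in\cO_r$. The claim follows.

{\bf 5.} The functions $h_k=\frac{2\pi}k\log|\cD_k|$ are subharmonic in $\RE\ld>\beta$, and $\Delta h_k$ is $4\pi^2/k$ times the counting measure of the zeros of $\cD_k$. By \eqref{upper}, \eqref{limit} and (c), every sequence $k\to\infty$ has a subsequence along which $h_k\to h$ in $L^1_{\rm loc}$, where $h=-\RE\cF$ in $\RE\ld>\Lambda_0$. Along this subsequence the measures $\Delta h_k$ are bounded on compact sets. All zeros in $\cO_r$ lie in the compact set $\overline{\cO_r}\cap\{\RE\ld\le\Lambda_0\}$, so their number is $O(k)$.

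Suppose that this number is $o(k)$ along some sequence $k\to\infty$. A corresponding limit $h$ is then harmonic in $\cO_r$. Since $\cO_r$ is simply connected, $-h$ is the real part of a holomorphic function on $\cO_r$. After adding an imaginary constant, this function continues $\cF$. This contradicts Step 4, and the lower bound follows.
\end{proof}

\subsection{Semigroup estimates}
From now on $U$ is saddle-free.

\begin{lemm}\label{lemm:flow}
The periods of a saddle-free flow are bounded. For each integer $m\ge0$, the norm of $e^{-tA}$ on $H^m(\Omega)$ grows at most polynomially in $t$.
\end{lemm}

\begin{proof}
A center is isolated in its level set. Every other component of a level set of $\psi$ in $\overline\Omega$ is therefore a regular closed curve, hence a periodic orbit. The period $\tau(x)$ is continuous away from the centers, and it tends to $2\pi/\sqrt{\det M(x_0)}$ at a center $x_0$. So it is bounded.

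The matrix $\na\Phi_t(x)$ at $t=\tau(x)$ fixes $U(x)$ and has determinant one. It is thus unipotent, and it is bounded uniformly in $x$. It follows that $|\na\Phi_t|\le C(1+|t|)$ on $\overline\Omega$. For $j\ge2$, $\na^j\Phi_t$ solves the same linear ODE as $\na\Phi_t$, with a source that is polynomial in the derivatives of lower order. By Duhamel's formula and induction, every derivative of $\Phi_t$ grows at most polynomially.
\end{proof}

Let $s_k$ be the supremum of $0$ and of the real parts of the eigenvalues of $L_k$. The energy identity for \eqref{lin} gives $s_k\le\kappa$ for all $k\in\Rr$.

\begin{prop}\label{prop:semigroup}
Let $k\in\Rr$. Eigenfunctions of $L_k$ with $\RE\ld>0$ belong to $C^\infty(\overline\Omega)$. For every $\alpha'>s_k$ and every integer $m\ge0$, there is $C=C(k,m,\alpha')$ such that for all smooth $F\in X_k$,
\begin{equation}\label{semigroup}
\|e^{tL_k}F\|_{H^m}\le Ce^{\alpha't}\|F\|_{H^m},\qquad t\ge0 .
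\end{equation}
\end{prop}

\begin{proof}
On $X_k$ we have Duhamel's formula
\begin{equation}\label{Duhamel}
e^{tL_k}=e^{t(N-A)}+\int_0^te^{(t-s)(N-A)}K_ke^{sL_k}\,ds .
\end{equation}
The first term has norm at most $1+\beta t$, and the second is compact. Applying $P_k$ to both sides, we see that the essential growth bound of $e^{tL_k}$ is at most $0$. If the growth bound of a semigroup exceeds its essential growth bound, then it is the real part of an eigenvalue of the generator \cite[Chapter IV, Corollary 2.11]{EN}. This proves \eqref{semigroup} for $m=0$.

For $m\ge1$ and $F\in X_k\cap H^{m-1}$, \eqref{divcurl} gives
\begin{equation}\label{gain}
\|K_kF\|_{H^m}=\|B_kv\|_{H^m}\le C\|v\|_{H^m}\le C\|F\|_{H^{m-1}} .
\end{equation}
Since $\alpha'>0$, \eqref{semigroup} follows by induction from \eqref{Duhamel}, \eqref{gain} and Lemma \ref{lemm:flow}. Finally, an eigenfunction satisfies $F=R(1+NR)K_kF$. By Lemma \ref{lemm:flow}, $R$ is bounded on every $H^m$ when $\RE\ld>0$. So \eqref{gain} shows that $F$ is smooth.
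\end{proof}

\subsection{Nonlinear instability}
We prove Theorem \ref{theo:nonlin} by Grenier's method \cite{Grenier}, choosing the eigenvalue as in \cite{BMN}. Only finitely many wave numbers enter the construction, so the dependence on $k$ in \eqref{semigroup} is harmless. Let $\mathbb P$ be the Leray projection on $\Omega_\ell$, and let $L$ be the full linearized Euler operator at $(U,0)$.

{\bf 1.} By Theorem \ref{theo:spec},
\[
\Lambda:=\sup\{s_k:\ k\in\tfrac{2\pi}\ell\Zz\}\in[\sigma_*,\kappa].
\]
Choose $k_0\in\frac{2\pi}\ell\Zz$ and an eigenvalue $\ld$ of $L_{k_0}$ with $\alpha:=\RE\ld>\Lambda/2$. Its eigenfunction $(v,w)$ is smooth, and we take it real if $k_0=0$ and $\ld\in\Rr$. Set
\[
u_1=\RE\big(e^{\ld t+ik_0z}(v,w)\big),\qquad\phi=u_1|_{t=0}.
\]
If $k_0\ne0$ or $\ld\notin\Rr$, the real and imaginary parts of $e^{ik_0z}(v,w)$ are linearly independent. Hence in every case $\|u_1(t)\|\ge c_0e^{\alpha t}$ for some $c_0>0$.

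For $j\ge2$, define $u_j$ by
\[
\p_tu_j=Lu_j-\sum_{i=1}^{j-1}\mathbb P(u_i\cdot\na u_{j-i}),\qquad u_j|_{t=0}=0 .
\]
The field $u_j$ contains only the wave numbers $lk_0$ with $l\in\Zz$, $|l|\le j$. We apply \eqref{semigroup} to each of them with some $\alpha'\in(\Lambda,2\alpha)$. In terms of the velocity, \eqref{semigroup} costs one derivative. By induction on $j$,
\begin{equation}\label{uj}
\|u_j(t)\|_{H^m}\le C_{j,m}e^{j\alpha t}\quad\text{for all }m\ge0,\ t\ge0 .
\end{equation}
Let $u^a=\sum_{j=1}^n\delta^ju_j$, where $n$ is chosen below, and let $\vartheta(t)=\delta e^{\alpha t}$. The residual is
\[
\mathcal R:=\p_tu^a-Lu^a+\mathbb P(u^a\cdot\na u^a)=\sum_{i,j\le n,\ i+j>n}\delta^{i+j}\,\mathbb P(u_i\cdot\na u_j).
\]
As long as $\vartheta\le1$, \eqref{uj} gives $\|u^a\|_{H^4}\le C_n\vartheta$ and $\|\mathcal R\|_{H^3}\le C_n\vartheta^{n+1}$.

{\bf 2.} We recall two facts from the classical local theory \cite{Tem}. The solution $u$ with smooth data $(U,0)+\delta\phi$ exists and remains smooth as long as its $H^3$ norm is bounded. Moreover, $\|(1-\mathbb P)(f\cdot\na g)\|_{H^3}\le C\|f\|_{H^3}\|g\|_{H^3}$ for divergence-free fields $f,g$ tangent to the boundary.

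The error $\tilde u=u-(U,0)-u^a$ vanishes at $t=0$ and satisfies
\[
\p_t\tilde u+\mathbb P\big[u\cdot\na\tilde u+\tilde u\cdot\na\big((U,0)+u^a\big)\big]=-\mathcal R .
\]
The preceding pressure estimate and the usual commutator estimate yield
\[
\frac d{dt}\|\tilde u\|_{H^3}\le C_*\big(1+\|u^a\|_{H^4}+\|\tilde u\|_{H^3}\big)\|\tilde u\|_{H^3}+\|\mathcal R\|_{H^3},
\]
where $C_*$ does not depend on $n$ or $\delta$. Fix $n$ such that $(n+1)\alpha>3C_*$. As long as $\vartheta$, $\|u^a\|_{H^4}$ and $\|\tilde u\|_{H^3}$ are at most $1$, Gr\"onwall's inequality gives
\begin{equation}\label{error}
\|\tilde u(t)\|_{H^3}\le C_n'\vartheta(t)^{n+1}.
\end{equation}
Choose $\theta\in(0,1)$ with $(C_n+C_n')\theta\le\frac12$. By continuity, for every $\delta<\theta$ the solution exists and \eqref{error} holds until $\vartheta=\theta$, that is, on $[0,T_\delta]$.

{\bf 3.} By \eqref{uj} and \eqref{error},
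\[
\|u(T_\delta)-(U,0)-\delta u_1(T_\delta)\|\le C\theta^2,\qquad\|\delta u_1(T_\delta)\|\ge c_0\theta,
\]
with $C$ independent of $\theta$ and $\delta$. Decreasing $\theta$ so that $C\theta\le c_0/2$, we obtain the first assertion with $\nu=c_0\theta/2$. If $L_0$ has no unstable eigenvalue, then $k_0\ne0$. In that case $u_1$ is orthogonal to all fields independent of $z$, and the same two inequalities give the last assertion. This proves Theorem \ref{theo:nonlin}.\qed

\appendix
\section{The projection onto the constraints}
The operators $B_k$ are bounded on $L^2$ uniformly in $k\ge1$, so \eqref{smoothing} is a consequence of the following lemma.

\begin{lemm}\label{lemm:proj}
There is $C=C(\Omega,\eps)$ such that $\|JP_kF\|\le C\|(1-k^{-2}\Delta)^{-1/2}F\|_{L^2(\Rr^2)}$ for all $k\ge1$ and $F\in\cH$.
\end{lemm}

\begin{proof}
Let $f\in L^2(\Omega;\Cc^2)$, with orthogonal Hodge decomposition $f=\na q+\na^\perp\chi+h$. Here $q\in H^1$, $\chi\in H^1_0$, and $h$ is divergence-free, curl-free and tangent to the boundary. On the torus, boundary conditions are omitted. Using the Neumann and Dirichlet Laplacians, set
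\[
q'=(1-k^{-2}\Delta_N)^{-1}q,\qquad\chi'=(1-\eps^2k^{-2}\Delta_D)^{-1}\chi,\qquad v=\na q'+\na^\perp\chi'+h .
\]
The field $v\in H^1$ is tangent to the boundary, with $\dv v=k^2(q'-q)$ and $\curl v=\eps^{-2}k^2(\chi'-\chi)$. Hence
\[
V=\big(v,\ ik(q'-q),\ \eps^{-1}k(\chi'-\chi)\big)\in X_k .
\]
For every $\tilde V\in X_k$ with first component $\tilde v$, integration by parts gives
\[
\langle V,\tilde V\rangle=\big\langle v-\na(q'-q)-\na^\perp(\chi'-\chi),\tilde v\big\rangle=\langle f,\tilde v\rangle .
\]
Thus $V=P_kJ^*f$, and in particular $\|V\|\le\|f\|$. By \eqref{divcurl}, $\|\na v\|\le Ck\|f\|$. By the spectral theorem, $\|\na q'\|\le\|\na q\|$ and $\|\na\chi'\|\le\|\na\chi\|$. Therefore
\[
\|V\|+k^{-1}\|\na V\|\le C\|f\| .
\]
Using an extension operator that is bounded on both $L^2$ and $H^1$, we extend $V$ to $\Rr^2$ so that $\|(1-k^{-2}\Delta)^{1/2}V\|_{L^2(\Rr^2)}\le C\|f\|$. Then
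\[
|\langle JP_kF,f\rangle|=|\langle F,V\rangle|\le C\|(1-k^{-2}\Delta)^{-1/2}F\|_{L^2(\Rr^2)}\|f\|,
\]
and the lemma follows by duality.
\end{proof}

\end{document}
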